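\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Kho}{\widetilde{\mathrm{Kh}}{}_{\mathrm o}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
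\newcommand{\cK}{\mathcal K}
\newcommand{\ee}{\mathbf e}
\newcommand{\tor}{\mathfrak t}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title{Odd Khovanov homology and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the rational odd Khovanov homology of a knot is thin, then its Jones polynomial is determined by the linking form and Reidemeister torsion of the branched double cover. The torsion prescribes orders of vanishing at the cusp for modular forms with values in the Weil representation of the linking form. The quantum gradings of odd Khovanov homology are twice the weights of free generators of the resulting module. In particular, the reduced Khovanov homology of a quasi-alternating knot depends only on its branched double cover. We also deduce that knots with thin mod $2$ Khovanov homology and a given prime determinant have only finitely many Jones polynomials.
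\end{abstract}

\maketitle

\section{Introduction}

Odd Khovanov homology was introduced by Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS} with the branched double cover $\Sigma(K)$ of a knot $K$ in mind. Modulo $2$ it is the second page of the spectral sequence of \cite{OS}, which converges to the Heegaard Floer homology of $\Sigma(K)$. The theory has since acquired a stable homotopy type \cite{SSS} and computable second Steenrod squares \cite{Sch,Raj}. These refinements are constructed separately in each quantum grading, and it is precisely the quantum grading that has lacked an interpretation in terms of $\Sigma(K)$. The spectral sequence does not preserve it, and Watson \cite{Wat} found knots with the same branched double cover and different Khovanov homology.

A few numbers are known to pass from $\Sigma(K)$ to the Jones polynomial $V_K$. These include its values at some roots of unity \cite{LM}, and a combination of $V_K'(-1)$ with the signature $\sigma(K)$, which Mullins \cite{Mul} identified with the Casson--Walker invariant. Among alternating knots much more is true: Greene \cite{Gre2} recovers a diagram up to mutation from the correction terms of $\Sigma(K)$. Here we recover the whole quantum grading for a much larger class of knots, by a formula that does not involve a diagram.

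Write $\Kho^{i,j}(K)$ for reduced odd Khovanov homology with rational coefficients, so that $V_K(t)=\sum(-1)^it^{j/2}\dim\Kho^{i,j}(K)$. We call $K$ {\em thin} if $j-2i$ is constant on the non-zero groups. Every knot whose reduced mod $2$ Khovanov homology lies on one diagonal is thin, and this includes all quasi-alternating knots \cite{MO}. The class is strictly larger than that. For example it contains the torus knot $T(3,4)$ \cite[\S5]{ORS}, the smallest knot on which the Steenrod squares of \cite{Sch} are non-zero.

Let $H=H_1(\Sigma(K);\Z)$. The linking form gives rise to the Weil representation of $\SL$ on $\C[H]$, and the Reidemeister torsion of $\Sigma(K)$ can be normalized to an even function $m_K\colon H\to\Q$ with $m_K(0)=0$. Both are recalled in Section \ref{sec:forms}. Let $M_k(K)$ be the space of modular forms $F=(F_x)_{x\in H}$ of weight $k$ for this representation, holomorphic on the upper half plane and subject to
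\[
F_x=O\big(q^{m_K(x)}\big)\qquad\text{for all }x\in H.
\]
The sum $M(K)$ of these spaces is a graded module over the ring $R=\C[c_4,c_6]$ of scalar modular forms. It splits into the parts $M^\pm(K)$ on which $F_{-x}=\pm F_x$.

\begin{theorem}\label{thm:main}
Let $K$ be a thin knot. Then $M(K)$ is a free $R$-module.
\begin{enumerate}
\item The dimension of $\Kho^{i,2k}(K)$ is the number of free generators of weight $k$ if $i=k+\sigma(K)/2$, and is zero otherwise.
\item The Jones polynomial of $K$ is
\[
V_K(t)=(1-t^4)(1-t^6)\sum_{k\in\Z}\big(\dim M^+_k(K)-\dim M^-_k(K)\big)\,t^k.
\]
\end{enumerate}
\end{theorem}

For the right-handed trefoil the generators are the vector-valued theta series of the root lattice $A_2$, its Serre derivative, and $\eta^8$. They have weights $1,3,4$, and $V_K=t+t^3-t^4$. For $T(3,4)$ one replaces $A_2$ by $E_6$ and $\eta^8$ by $\eta^{16}$, and gets $V_K=t^3+t^5-t^8$.

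\begin{corollary}\label{cor:cover}
Let $K$ and $K'$ be thin knots whose branched double covers are homeomorphic as oriented manifolds. Then $V_K=V_{K'}$ and $\Kho^{i,j}(K)\cong\Kho^{i,j}(K')$ for all $i,j$. If both knots are quasi-alternating, their reduced even and odd Khovanov homologies agree over $\Z$.
\end{corollary}

When $\Sigma(K)$ is an L-space, $m_K$ equals $\pm\frac12(d-d(0))$, where $d$ is the Heegaard Floer correction term \cite{Rus}. So for quasi-alternating knots Theorem \ref{thm:main} relates the two gradings at the ends of the spectral sequence of \cite{OS}. They are the weights and the exponents of the same modular forms.

Modular forms can be differentiated, and this leads to restrictions on the Jones polynomial.

\begin{theorem}\label{thm:prime}
Let $K$ be a thin knot with prime determinant $p$.
\begin{enumerate}
\item The exponents that occur in $V_K$ with positive coefficient form an arithmetic progression with difference $2$. So do those with negative coefficient.
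\item If the reduced mod $2$ Khovanov homology of $K$ lies on one diagonal, then $V_K$ has span at most $p$. For each $p$, only finitely many polynomials occur in this way.
\end{enumerate}
\end{theorem}

The bound is attained by $T(2,p)$. The second statement fails for determinant $9$, as one sees by twisting the ribbon band of the square knot \cite{HW}.

To prove Theorem \ref{thm:main} we associate to a knot diagram a line bundle on a family of abelian varieties over the moduli of elliptic curves, and compute its cohomology in three ways. The cube of resolutions gives odd Khovanov homology, the Heisenberg group gives the Weil representation, and the toric fibre over the cusp gives the torsion. Some hypothesis on $K$ is needed, as $T(3,5)$ shows in Section \ref{ss:thick}. We work over $\C$ throughout, so the argument does not determine the Steenrod squares.

Several ingredients have precedents. Replacing a crossing by a line bundle of degree $\pm1$ on a cubic curve is suggested by mirror symmetry for the punctured torus \cite{LP}, and line bundles on powers of an elliptic curve are used to define $3$-manifold invariants in \cite{GKMP}. Daemi \cite{Dae} obtained a spectral sequence from odd Khovanov homology to a group of rank $\det K$ by gauge theory. Our calculation at the cusp is close in spirit to lattice cohomology \cite{Nem} and to the spanning tree model of \cite{Gre1}. For alternating diagrams the sections of our line bundles are weak Jacobi forms, whose generators were found by Wirthm\"uller \cite{Wir} for the lattices $A_n$ and by Wang and Williams \cite{WW} in rank two.

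\section{Modular forms and torsion}\label{sec:forms}

We write $\ee(x)=\exp(2\pi ix)$ and $q=\ee(\tau)$, where $\tau$ lies in the upper half plane $\HH$.

\subsection{Vector-valued modular forms}
Let $\Mb$ be the compactified moduli stack of complex elliptic curves, regarded as an analytic orbifold. It is obtained from $[\HH/\SL]$ by gluing in a disc $\Delta$ with coordinate $q$, and is isomorphic to the weighted projective line $\mathbb P(4,6)$. The Hodge bundle $\omega$ generates its Picard group, $\bigoplus_kH^0(\omega^k)=R$, and $H^1(\omega^k)=0$ for $k\geq0$. See \cite{CF} for this point of view on vector-valued forms.

Let $H$ be an abelian group of odd order with a non-degenerate symmetric form $b\colon H\times H\to\Q/\Z$. There is a unique even function $\beta\colon H\to\Q/\Z$ with $\beta(x+y)-\beta(x)-\beta(y)=b(x,y)$. The {\em Weil representation} $\varrho$ of $\SL$ on $\C[H]$ is given by
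\[
\varrho\begin{pmatrix}1&1\\0&1\end{pmatrix}[x]=\ee(\beta(x))\,[x],\qquad
\varrho\begin{pmatrix}0&-1\\1&0\end{pmatrix}[x]=\frac{\gamma}{\sqrt{|H|}}\sum_{y}\ee(-b(x,y))\,[y],
\]
where $\gamma=|H|^{-1/2}\sum_x\ee(-\beta(x))$ is a fourth root of unity.

\begin{definition}
An {\em exponent function} for $(H,b)$ is an even lift $m\colon H\to\Q$ of $\beta$ with $m(0)=0$. It defines a vector bundle $\cV(m)$ on $\Mb$. The local sections are the holomorphic $\C[H]$-valued functions with $F(g\tau)=\varrho(g)F(\tau)$, and the $q^{m(x)}[x]$ form a frame at the cusp. We put $M_k(m)=H^0(\cV(m)\otimes\omega^k)$ and $M(m)=\bigoplus_kM_k(m)$.
\end{definition}

Notice that $-m$ is an exponent function for $(H,-b)$, and that $\cV(-m)$ is dual to $\cV(m)$. The involution $x\mapsto-x$ splits $M(m)$ into submodules $M^\pm(m)$. Since $\varrho(-1)[x]=\gamma^2[-x]$, one of them lives in even weights and the other in odd weights.

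\begin{lemma}\label{lm:weights}
Assume $\cV(m)\cong\bigoplus_l\omega^{-k_l}$. Then $M(m)$ is free on generators of weights $k_l$. The submodule $M^\pm(m)$ has $(|H|\pm1)/2$ generators, and for either sign their weights add up to $6\sum_{x\in H}m(x)$.
\end{lemma}

\begin{proof}
Only the last claim needs an argument. Write the generators of $M^\pm(m)$ in the basis of non-zero vectors $[x]\pm[-x]$, and take the determinant. This is a scalar modular form with character whose weight is the sum in question. It has no zero on $\HH$, and since $m(0)=0$ it has order $\frac12\sum_xm(x)$ at the cusp. By the valence formula its weight is $12$ times this order.
\end{proof}

\subsection{Reidemeister torsion}\label{ss:torsion}
Let $Y$ be a closed oriented $3$-manifold such that $H=H_1(Y;\Z)$ has odd order, and let $b$ be its linking form. The Reidemeister torsions of $Y$ at the non-trivial characters $\chi$ of $H$ are the values $\chi(\tor)$ of an element $\tor=\sum\tor(x)[x]\in\Q[H]$ of augmentation zero. This element is well defined up to the units $\pm[g]$ with $g\in H$. We use three facts from \cite{Tur}; for the second see also \cite{DM}.
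\begin{enumerate}
\item[(T1)] One can choose $\tor$ to be an even function on $H$.
\item[(T2)] For a suitable overall sign, $\tor(x+y)-\tor(x)-\tor(y)+\tor(0)\equiv b(x,y)\bmod\Z$.
\item[(T3)] Let $\langle g_u\mid r_v\rangle$ be the presentation of $\pi_1(Y)$ given by a Heegaard splitting, let $F=(\partial r_v/\partial g_u)$ be its Fox matrix, and let $h_v\in H$ be the class of the loop dual to the disc with boundary $r_v$. For each $v$ there is a unit $\pm[g]$ such that for all $u$ and all $\chi\neq1$ the $(v,u)$ cofactor of $\chi(F)$ equals $\pm\chi(g)\chi(\tor)(\chi(g_u)-1)(\chi(h_v)-1)$.
\end{enumerate}
As $|H|$ is odd, (T1) and (T2) determine $\tor$ uniquely, and $\tor-\tor(0)$ is an exponent function for $(H,b)$. For $Y=\Sigma(K)$ we denote it by $m_K$, and set $M(K)=M(m_K)$. Our sign convention for $b$ is fixed in Section \ref{ss:tait}. It gives $m_K=(0,\frac13,\frac13)$ for the right-handed trefoil.

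\section{A line bundle for odd Khovanov homology}

Theorem \ref{thm:main} is trivial for the unknot, so we fix a diagram of a non-trivial knot $K$ without nugatory crossings. Let $n_\pm$ be the numbers of positive and negative crossings.

\subsection{The Tait graph}\label{ss:tait}
Choose a checkerboard colouring. The plane graph $G$ has the black regions as its vertex set $V$ and the crossings as its edge set $E$. It has no loops or bridges. Put $\eps_e=1$ if the $0$-smoothing at $e$ joins the two black corners, and $\eps_e=-1$ otherwise. For $A\subset E$ we write $A_\pm$ for the edges of $A$ with $\eps_e=\pm1$.

Let $\Lambda=\Z^V/\Z$ be the lattice of integer functions on $V$ modulo constants. An edge $e$ oriented from $u$ to $v$ defines the element $e(x)=x_v-x_u$ of $\Lambda^*$. The Goeritz form is
\[
Q(x,y)=\sum_{e\in E}\eps_e\,e(x)e(y),
\]
which we also regard as a map $\Lambda\to\Lambda^*$. By \cite{GL} we have $H=\Lambda^*/Q\Lambda$, the linking form is $b=Q^{-1}\bmod\Z$, and
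\begin{equation}\label{eq:GL}
-\sigma(K)=\sign Q+n_+-|E_+|.
\end{equation}
Let $\nu$ be the number of negative eigenvalues of $Q$.

For $A\subset E$ let $S_A$ be the smoothing which joins the black corners exactly at the crossings in $A$. It uses $i(A)=|E_+\setminus A|+|A_-|$ many $1$-smoothings. We identify $A$ with the spanning subgraph it defines, and let $\Lambda_A\subset\Lambda$ be the common kernel of its edges. The black side of $S_A$ is homotopy equivalent to $A$, so Mayer--Vietoris and Alexander duality give
\begin{equation}\label{eq:NA}
N_A:=\widetilde H_0(S_A)\cong\Lambda_A^*\oplus H^1(A).
\end{equation}

The reduced odd Khovanov complex of \cite{ORS} is $\bigoplus_A\ext N_A$, where $\ext^aN_A$ has bidegree
\begin{equation}\label{eq:bidegree}
(i,j)=\big(i(A)-n_-,\ \rank N_A-2a+i(A)+n_+-2n_-\big).
\end{equation}
A merge acts by the map induced on circles. A split acts by left multiplication with the difference of the two new circles, ordered by an arrow at the crossing. These maps are multiplied by signs which make the cube a complex. On the faces of types X and Y both composites vanish. There one requires the product of the four signs to take one value on all faces of type X and the opposite value on all faces of type Y. The homology is independent of these choices \cite{ORS,Put}.

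\subsection{A family of abelian varieties}
The following construction works for any connected graph $G$. The hyperplanes $e(x)\in\Z$ cut $\Lambda_\R$ into polytopes, which we call {\em cells}. Their vertices are the points of $\Lambda$, and each $1$-cell joins a point $x$ to $x+1_S$, where $1_S$ is the indicator function of a subset of $V$.

Over $\HH$ take the family with fibres $\Lambda_\C/(\Lambda+\tau\Lambda)$. We extend it over $\Delta$ by Mumford's construction \cite{Mum1}. The cones over the cells in $\Lambda_\R\times\{1\}$ form a fan. The associated toric variety contains the torus with coordinates $z=\ee(x)$ and $q$, and $\lambda\in\Lambda$ acts by $z\mapsto q^\lambda z$. Over $|q|<1$ the quotient is proper and flat. We obtain a family
\[
\pi\colon\cX_G\to\Mb.
\]
The fibre $X_0$ over the cusp is the union of the images of complete toric varieties $X_B$, one for each cell $B$ modulo $\Lambda$.

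If $G$ is a single edge, $\cX_G$ is the universal generalized elliptic curve. In this case $R^1\pi_*\cO=\omega^{-1}$, and the zero section has normal bundle $\omega^{-1}$. In general each edge $e$ which is not a loop defines a map $p_e$ from $\cX_G$ to the universal curve. We let the Cartier divisor $Z_e$ be the preimage of the zero section.

\begin{lemma}\label{lm:family}
\begin{enumerate}
\item There is an exact sequence of sheaves on $X_0$
\[
0\longrightarrow\cO_{X_0}\longrightarrow\bigoplus_{\dim B=0}\cO_{X_B}\longrightarrow\bigoplus_{\dim B=1}\cO_{X_B}\longrightarrow\cdots,
\]
where $B$ runs over the cells modulo $\Lambda$.
\item The maps $p_e^*$ and the cup product give $R^j\pi_*\cO\cong\ext^j(\Lambda^*\otimes\omega^{-1})$.
\item If $A$ is a forest, the equations of the $Z_e$ with $e\in A$ form a regular sequence and cut out a copy of $\cX_{G/A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
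For (1), work on the toric chart of a cell $P$. A monomial $q^jz^\xi$ is non-zero on $X_B$ exactly when $B$ lies in the face of $P$ on which $j+\xi$ vanishes. So in each multidegree the sequence is zero or the augmented cochain complex of a polytope.

Since $H^*(X_B,\cO)=\C$ and $\Lambda_\R$ is contractible, the same resolution shows that the toric $\Lambda$-cover of $X_0$ has $H^*(\cO)=\C$. Hence $H^*(X_0,\cO)=H^*(\Lambda;\C)=\ext\Lambda_\C^*$, naturally in $G$. The edges of a spanning tree form a basis of $\Lambda^*$. The map in (2) defined by this basis is therefore an isomorphism on the fibre $X_0$, as it is on the smooth fibres, and (2) follows by base change.

Statement (3) is clear over $\HH$. Over $\Delta$ the intersection lies in the charts of the cells on which all $e\in A$ are constant. After translating by $\Lambda$ we may assume these constants are $0$. As $A$ extends to a basis of $\Lambda^*$, the union of these charts is the product of $(\C^*)^A$ with the toric variety of $G/A$, and the $Z_e$ are given by $z^e=1$.
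\end{proof}

\subsection{The spectral sequence}
We return to the Tait graph, and define a line bundle on $\cX_G$ by
\[
\cL=\cO\Big(\sum_{e\in E}\eps_eZ_e\Big).
\]

\begin{proposition}\label{prop:ss}
There is a spectral sequence of coherent sheaves on $\Mb$ converging to $R^*\pi_*\cL$, with
\[
E_2=\bigoplus_{i,j}\Kho^{i,j}(K)\otimes\omega^{j/2+c}
\]
for some $c\in\Z$. The summand indexed by $(i,j)$ has filtration degree $i$ and total degree $\nu+i-(j+\sigma(K))/2$.
\end{proposition}

\begin{proof}
The sheaf $\cO(Z_e)$ has the subsheaf $\cO$ with quotient $\cO_{Z_e}\otimes\omega^{-1}$. The sheaf $\cO(-Z_e)$ is quasi-isomorphic to $\cO\to\cO_{Z_e}$, which has the subcomplex $\cO_{Z_e}[-1]$. Taking the derived tensor product of these two-step filtrations, we get a decreasing filtration of $\cL$ by $i(A)-n_-$, with graded pieces
\[
\cK_A\otimes\omega^{-|A_+|}[-|A_-|],\qquad\text{where }\ \cK_A={\bigotimes_{e\in A}}^{\mathbf L}\,\cO_{Z_e}.
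\]
We use the spectral sequence obtained by applying $R\pi_*$.

{\em The $E_1$-term.} Choose a maximal forest in $A$. By Lemma \ref{lm:family}(3) its edges contribute the structure sheaf of $\cX_{G/A}$. For each other edge of $A$ the map $p_e$ vanishes on $\cX_{G/A}$, so this edge contributes a factor $\cO\oplus\omega[1]$. By Lemma \ref{lm:family}(2) we get $R^l\pi_*\cK_A=W_A^l\otimes\omega^{-l}$, where
\[
W_A=\ext\Lambda_A^*\otimes\ext H_1(A),
\]
with complex coefficients, $\Lambda_A^*$ in degree $1$, and $H_1(A)$ in degree $-1$. In total degree $n=l+|A_-|$ the vertex $A$ thus contributes copies of $\omega^{i(A)-n-|E_+|}$. The differential $d_1$ preserves this power of $\omega$. It is therefore a constant matrix, and can be computed on one smooth fibre.

{\em The edge maps.} On a smooth fibre, near the support of $\cK_A$, each $e\in A$ is a holomorphic function. There $\cK_A$ is the Koszul algebra on generators $y_e$ with $dy_e=e$. A cycle $\sum c_ee\in H_1(A)$ gives the closed element $\sum c_ey_e$, and $\Lambda_A^*$ comes from $H^1(\cO)$ by restriction. This identifies the hypercohomology of $\cK_A$ with $W_A$ as an algebra, compatibly with enlarging $A$.

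For $f\in E_-\setminus A$, the edge map is the resulting algebra map $r_f\colon W_A\to W_{A\cup f}$. For $e\in A_+$, it is the connecting homomorphism $\partial_e\colon W_A\to W_{A\setminus e}$, which is an odd map of $W_{A\setminus e}$-modules. If $e$ is a bridge of $A$, then $W_A$ is generated by $1$ and $\partial_e(1)=e$. Here we normalize $R^1\pi_*\cO=\omega^{-1}$ on the universal curve by the extension class of $\cO(0)$. If $e$ lies on a cycle of $A$, then $\cK_A$ and $\cK_{A\setminus e}$ have the same support, and $\partial_e$ is induced by $\partial/\partial y_e$.

Record the shift $[-|A_-|]$ by a product $u_A$ of odd symbols $u_f$, $f\in A_-$, so that $d_1=\sum u_fr_f+\sum\partial_e$. Let $e^*\in H^1(A)$ be the class which reads off the coefficient of $e$ in a cycle. The classes $e\in\Lambda_A^*$ act on $W_Au_A$ by left multiplication, and the classes $e^*$ act by contraction. By \eqref{eq:NA} this makes $W_Au_A$ a free $\ext N_A$-module on $g_A=o_Au_A$, where $o_A$ generates the top exterior power of $H_1(A;\Z)$.

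An edge map from $A$ to $A'$ anticommutes with all these operators. For a merge it sends $g_A$ to $\pm g_{A'}$. For a split it sends $g_A$ to $\pm e\cdot g_{A'}$ or $\pm f^*\cdot g_{A'}$. Under \eqref{eq:NA} the class $e$ or $f^*$ is the difference of the two new circles, for arrows determined by the orientations of the edges. So we have the maps of \cite{ORS}, up to a sign for each edge and a factor $(-1)^a$ on $\ext^aN_A$ for each merge. We remove this factor by rescaling $\ext^aN_A$ by $(-1)^{ak(A)}$, where $k(A)$ is the number of merges on a path from the initial vertex of the cube to $A$. This multiplies all splits starting at $A$ by the same sign.

{\em The signs.} Since $d_1^2=0$, only the faces of types X and Y have to be checked. Such a face leads from $A\cup e$ to $A\cup f$, where $e\in E_+$ and $f\in E_-$ join the same two components of $A$. Both of its splits start at $A\cup e$, so the rescaling does not affect the product of its signs. Let $y$ be a cycle in $A\cup\{e,f\}$ with coefficient $1$ on $f$. Use the generator $g_A$ at $A$ and at $A\cup e$, the generator $u_fg_A$ at $A\cup f$, and the generator $yu_fg_A$ at $A\cup\{e,f\}$. Then three of the four signs are positive, and the sign of the edge from $A\cup\{e,f\}$ to $A\cup f$ is the coefficient of $e$ in $y$. So the product records whether $e$ and $f$ point in the same direction, which is also what distinguishes type X from type Y. Hence $(E_1,d_1)$ is a reduced odd Khovanov complex.

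{\em The gradings.} The summand $\ext^aN_A$ has total degree $n=a-b_1(A)+|A_-|$, and $\rank N_A=\rank Q-|A|+2b_1(A)$. Substituting in \eqref{eq:bidegree} gives
\[
j-2i=\rank Q-2n+n_+-|E_+|.
\]
By \eqref{eq:GL} the right hand side is $2(\nu-n)-\sigma(K)$. This gives the total degree, and shows that $i(A)-n-|E_+|$ differs from $j/2$ by a constant.
\end{proof}

\begin{corollary}\label{cor:split}
Let $K$ be thin. Then $\Kho^{i,j}(K)$ is supported on the diagonal $j-2i=-\sigma(K)$, the sheaves $R^n\pi_*\cL$ vanish for $n\neq\nu$, and
\[
\cE:=R^\nu\pi_*\cL\cong\bigoplus_{i,j}\Kho^{i,j}(K)\otimes\omega^{j/2+c}.
\]
\end{corollary}

\begin{proof}
The $E_2$-term lies in a single total degree, so the spectral sequence degenerates. On a smooth fibre $\cL$ is a non-degenerate line bundle of index $\nu$. Its cohomology is concentrated in degree $\nu$ and has dimension $|H|$ \cite[\S16]{Mum2}. So the total degree is $\nu$. On a diagonal, $j$ increases with $i$. Hence in the filtration of $\cE$ the subbundles involve higher powers of $\omega$ than the quotients. The extensions split because $H^1(\omega^k)=0$ for $k\geq0$.
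\end{proof}

\section{The direct image and the Weil representation}

From now on $K$ is thin. In this section we identify $\cE$ with a bundle of modular forms, for an exponent function that is still to be determined.

\subsection{Theta functions}\label{ss:theta}
Let
\[
\vartheta(\tau,x)=\sum_{k\in\Z+1/2}(-1)^{k-1/2}q^{k^2/2-1/8}\ee(kx),\qquad
\Theta(\tau,x)=\prod_{e\in E}\vartheta(\tau,e(x))^{\eps_e}.
\]
Multiplication by $\Theta$ identifies the local sections of $\cL$ over $\HH$ with the holomorphic functions on $\HH\times\Lambda_\C$ that transform like $\Theta$ under $\Lambda+\tau\Lambda$.

Let $\varphi\colon\Lambda_\R\to\R$ be the function which is affine on each cell and equal to $Q(x,x)/2$ on $\Lambda$. For $x\in\Lambda$ and small $y$ we have
\begin{equation}\label{eq:local}
\varphi(x+y)=\varphi(x)+Q(x,y)+\tfrac12\sum_{e\in E}\eps_e|e(y)|.
\end{equation}
Put $\Xi=\Lambda^*+\frac12\sum_ee$. For $\xi\in\Xi$ the function $\varphi+\xi$ is integral on $\Lambda$. By the product formula for $\vartheta$, multiplication by $\Theta$ identifies the pull-back of $\cL$ to the toric variety with a toric line bundle. On the chart of a cell $P$ its monomial sections are
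\begin{equation}\label{eq:monomials}
q^jz^\xi\quad\text{with }j\in\Z,\ \xi\in\Xi,\ \text{ and }\ j+\xi+\varphi\geq0\text{ on }P.
\end{equation}
For $\xi\in\Xi$ let $\bar\xi\in H$ be the unique element such that $2\bar\xi$ is the class of $2\xi$. This identifies $\Xi/Q\Lambda$ with $H$.

For $k=a+\tau\lambda$ with $a,\lambda\in\Lambda_\R$ define
\[
(U_kf)(\tau,x)=\ee\big(Q(\lambda,x+k/2)\big)\,f(\tau,x+k).
\]
Then $U_k\Theta=\pm\Theta$ for $k\in\Lambda+\tau\Lambda$. We also need the heat operator
\[
\nabla=q\partial_q-\tfrac12Q^{-1}(z\partial_z,z\partial_z),
\]
which multiplies $q^jz^\xi$ by $j-\frac12Q^{-1}(\xi,\xi)$. Each $U_k$ sends this monomial to a multiple of $q^{j+\xi(\lambda)+Q(\lambda,\lambda)/2}z^{\xi+Q\lambda}$, which has the same eigenvalue. So $\nabla$ commutes with all $U_k$. It is built from vector fields of the torus action, and therefore defines a $\C$-linear endomorphism of the sheaf $\cL$ over $\Delta$, compatible with restriction to $X_0$ and to the $X_B$. The induced operator on $\cE|_\Delta$ satisfies $\nabla(gf)=g\nabla f+q(\partial_qg)f$ for functions $g$ of $q$.

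\subsection{The Heisenberg group}
Let $\Lambda'=Q^{-1}\Lambda^*$. For $k\in\Lambda'+\tau\Lambda'$ the operator $U_k$ is an automorphism of $\cL$ over $\HH$ covering a translation. Its $|H|$-th power is $\pm1$, and we change its sign if necessary so that it has odd order. It is then the unique lift of this translation which has odd order and is conjugated to its inverse by $x\mapsto-x$. In particular, the action of $\SL$ on $\cL$ permutes the $U_k$ as it permutes the translations. The $U_k$ generate the finite Heisenberg group of $(H,b)$, compare \cite[\S23]{Mum2}.

The operators $U_a$ with $a\in\Lambda'$ extend over the cusp, and multiply $z^\xi$ by $\ee(b(\bar\xi,Qa))$. They split $\cE|_\Delta$ into eigenbundles $\cE_s$ with $s\in H$. Over $\HH$ the operator $U_{\tau\lambda}$ maps $\cE_s$ isomorphically to $\cE_{s+Q\lambda}$. Since $\cE$ has rank $|H|$, each $\cE_s$ is a line bundle.

By Corollary \ref{cor:split}, the cohomology of $\cL|_{X_0}$ is concentrated in degree $\nu$, where it equals $\cE/q\cE$.

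\begin{definition}
For $s\in H$ let $-\mu(s)$ be the eigenvalue of $\nabla$ on $\cE_s/q\cE_s$.
\end{definition}

\begin{proposition}\label{prop:weil}
The function $m=\mu-\mu(0)$ is an exponent function for $(H,b)$, and the dual of $\cE$ is isomorphic to $\cV(m)\otimes\omega^{c'}$ for some $c'\in\Z$.
\end{proposition}

\begin{proof}
The symmetry $x\mapsto-x$ shows that $\mu$ is even. By Lemma \ref{lm:family}(1), $\cE/q\cE$ is a subquotient of the cohomology of $\cL$ on the toric varieties $X_B$, which is graded by the monomials \eqref{eq:monomials}. Hence $\mu(\bar\xi)\equiv\frac12Q^{-1}(\xi,\xi)\bmod\Z$, and $m$ lifts $\beta$.

Over $\HH$ let $\mathcal N=\cE_0$. The operators $U_{\tau\lambda}$ give an isomorphism $\cE\cong\C[H]\otimes\mathcal N$, under which the Heisenberg group acts by the Schr\"odinger representation on $\C[H]$. This representation is irreducible. So the way in which $\SL$ permutes the $U_k$ determines a projective action on $\C[H]$, namely that of the Weil representation of $(H,b)$ or of $(H,-b)$. Since the Weil representation is linear, $\mathcal N$ becomes an $\SL$-equivariant line bundle and the isomorphism becomes equivariant. We extend $\mathcal N$ over the cusp by $\cE_0$.

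Choose a generator $g_s$ of each $\cE_s$ over $\Delta$, and write $\nabla g_s=a_s(q)g_s$, so that $a_s(0)=-\mu(s)$. Write $g_s=f_s\,[s]\otimes g_0$ with $f_s$ a function of $\tau$. As $\nabla$ commutes with the $U_{\tau\lambda}$, it multiplies $[s]\otimes g_0$ by $a_0(q)$. Hence $q\partial_qf_s=(a_s-a_0)f_s$, and $f_s$ is $q^{-m(s)}$ times a unit. The invariance of $g_s$ under $\tau\mapsto\tau+1$ now shows that the Weil representation is that of $(H,-b)$. Thus $\cE\cong\cV(-m)\otimes\mathcal N$, and $\mathcal N$ is a power of $\omega$.
\end{proof}

\section{The exponents at the cusp}

It remains to show that $\mu-\mu(0)=m_K$. We do this by computing how $\mu$ changes under translation by an edge $e_0$. Orient $e_0$ from $v_0$ to $v_1$, and let $f_0$ be the face of $G$ on its left.

\subsection{A sum over spanning trees}
Given a spanning tree $T$, orient its edges away from $v_0$. The other edges are dual to a spanning tree of the dual graph. Orient each of them so that the adjacent face which is further from $f_0$ in the dual tree lies on its left. With these orientations put
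\[
\theta_T=-\frac12\sum_{e\in T}e-\frac12\sum_{e\notin T}\eps_e\,e\ \in\ \Xi,\qquad\eps(T)=\prod_{e\in T}\eps_e.
\]

\begin{lemma}\label{lm:trees}
For $s\in H$ and $\delta\in\{0,1\}$ we have
\[
(-1)^\nu\,t^{\mu(s+\delta e_0)}=\sum_{T\colon\bar\theta_T=s}\eps(T)\,t^{\frac12Q^{-1}(\theta_T+\delta e_0,\,\theta_T+\delta e_0)}.
\]
\end{lemma}

\begin{proof}
Choose $\xi\in\Xi$ with $\bar\xi=s$. Put $\xi_\delta=\xi+\delta e_0$ and $u=\varphi+\xi_\delta+\frac12Q^{-1}(\xi_\delta,\xi_\delta)$. For $x\in\Lambda$ we have
\begin{equation}\label{eq:u}
u(x)=\tfrac12Q^{-1}(\xi_\delta+Qx,\xi_\delta+Qx).
\end{equation}
For a cell $P$ let $P_{\min}$ be the face on which $u$ is minimal.

The left hand side of the lemma is the Euler characteristic of $\cL|_{X_0}$ in the eigenspace $s+\delta e_0$, graded by the eigenvalues of $-\nabla$. We compute it with Lemma \ref{lm:family}(1). As $\Lambda$ acts freely on $\Xi$, we may fix the exponent $\xi_\delta$ of $z$ and sum over all cells $B$, instead of over cells modulo $\Lambda$. By \eqref{eq:monomials} and the \v Cech complex of the toric variety $X_B$ we get
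\[
(-1)^\nu t^{\mu(s+\delta e_0)}=\sum_B(-1)^{\dim B}\,t^{u(B)}\sum_{P\colon B\subset P_{\min}}(-1)^{\codim P}.
\]
Here $B$ runs over the cells on which $u$ is constant. The inner sum vanishes for all but finitely many $B$, since the $X_B$ are complete.

{\em Breaking ties.} Let $\zeta(x)=\frac12e_0(x)+\epsilon\sum_v(x_v-x_{v_0})$ for a small $\epsilon>0$, and put $u'=\varphi+\xi+\zeta$. For non-empty $S\subset V\setminus\{v_0\}$ we have $0<\zeta(1_S)<1$ and $e_0(1_S)\in\{0,1\}$. The slopes of $\varphi+\xi$ along $1$-cells are integers. So for both values of $\delta$, the slope of $u'$ along a $1$-cell is non-zero, and has the sign of the slope of $u$ whenever that is non-zero. In particular, each cell $P$ has a unique lowest vertex for $u'$, and this vertex lies in $P_{\min}$.

Collect the cells $B$ according to their highest vertex $x$ for $u'$. The sum of $(-1)^{\dim B}$ over the faces $B$ of $P_{\min}$ with highest vertex $x$ is $1$ if $x$ is the lowest vertex of $P_{\min}$. Otherwise it is $0$, because the descending link of $x$ in $P_{\min}$ is contractible. Therefore
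\begin{equation}\label{eq:index}
(-1)^\nu t^{\mu(s+\delta e_0)}=\sum_{x\in\Lambda}\ind(x)\,t^{u(x)},
\end{equation}
where $\ind(x)$ is the sum of $(-1)^{\codim P}$ over the cells with lowest vertex $x$. Notice that $\ind(x)$ does not depend on $\delta$.

{\em The local index.} Put $\theta=\xi+Qx$. By \eqref{eq:local}, $\ind(x)$ is the sum of $(-1)^{\codim C}$ over those cones $C$ of the arrangement $\{e(y)=0\}$ on which
\[
\psi(y)=\tfrac12\sum_e\eps_e|e(y)|+(\theta+\zeta)(y)
\]
is positive away from the origin. Choose a real $1$-cochain $(\kappa_e)$ on $G$ with negative counterclockwise circulation around each face other than $f_0$. Let $\psi_\kappa$ be obtained from $\psi$ by replacing $|e(y)|$ with $|e(y)-\kappa_e|$.

Consider the sum of $(-1)^{\codim P}$ over the cells $P$ of the arrangement $\{e(y)=\kappa_e\}$ on which $\psi_\kappa$ is bounded below. The cells with a given recession cone $C$ correspond to the bounded cells of an essential arrangement in $\Lambda_\R/\operatorname{span}C$, and these have Euler characteristic $1$. So this sum is $\ind(x)$.

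We can also collect the cells according to their lowest vertex for $\psi_\kappa$. No cycle has zero circulation, so the arrangement is simple, and its vertices correspond to the spanning trees $T$. With the orientations chosen above, an edge $e\notin T$ runs counterclockwise around its fundamental cycle. Hence $e(y)-\kappa_e>0$ at the vertex $T$. Near this vertex $\psi_\kappa$ is a constant plus $\sum_{e\in T}(\frac12\eps_e|y_e|+a_ey_e)$, where $y_e=e(y)-\kappa_e$ and
\[
\sum_{e\in T}a_e\,e=\theta+\zeta+\frac12\sum_{e\notin T}\eps_e\,e.
\]
This is a sum of functions of one variable each. So the vertex contributes $\eps(T)$ if all $|a_e|<\frac12$, and $0$ otherwise. In the basis $T$ the coordinates of $\zeta$ lie in $(0,1)$, and those of $\theta+\frac12\sum_{e\notin T}\eps_ee$ lie in $\Z+\frac12$. Thus all $|a_e|<\frac12$ exactly when $\theta=\theta_T$.

We have shown that $\ind(x)$ is the sum of $\eps(T)$ over the trees with $\theta_T=\xi+Qx$. The lemma follows from \eqref{eq:u} and \eqref{eq:index}.
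\end{proof}

Put $h=Q^{-1}e_0\in\Lambda_\R$. Evaluating Lemma \ref{lm:trees} and its derivative at $t=1$ gives
\begin{equation}\label{eq:difference}
\sum_{\bar\theta_T=s}\eps(T)=(-1)^\nu,\qquad
\mu(s+e_0)-\mu(s)=\frac{e_0(h)}2+(-1)^\nu\sum_{\bar\theta_T=s}\eps(T)\,\theta_T(h).
\end{equation}

\subsection{Fox calculus}
Up to orientation, $\Sigma(K)$ is obtained by doubling the complement of a neighbourhood of the dual graph of $G$, and regluing by $\eps_e$-fold Dehn twists along the meridians of the dual edges. Compare \cite[\S3]{Gre1} and \cite{GW}. This Heegaard splitting gives the presentation with a generator $g_v$ and a relator $r_v$ for each $v\neq v_0$, where $g_{v_0}=1$ and
\[
r_v=\prod_{e=uv}(g_vg_u^{-1})^{\eps_e}.
\]
The product is taken counterclockwise around $v$, and for $v=v_1$ we start it with $e_0$. The free group abelianizes to $\Lambda^*$, with $g_vg_u^{-1}\mapsto e$ and $r_v\mapsto Q1_v$. The loop $h_v$ of (T3) is homologous to $\pm g_v$, since both are sums of twisting curves.

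Let $N$ be the quotient of $\Lambda^*$ by the $Q1_v$ with $v\neq v_0,v_1$. We write $z^\theta$ for the element of $\Z[N]$ defined by $\theta\in\Lambda^*$.

\begin{lemma}\label{lm:fox}
Let $F$ be the Fox matrix of this presentation, and $T_0$ any spanning tree. In $\Z[N]$ the determinant of $F$ equals $\sum_T\eps(T)z^{\theta_T-\theta_{T_0}}$ up to a monomial factor.
\end{lemma}

\begin{proof}
We can label the faces $f$ of $G$ by elements $w_f\in N$ such that, for every oriented edge $e\neq e_0$, the labels on its left and right satisfy
\begin{equation}\label{eq:labels}
l_e-r_e=\eps_e\,e.
\end{equation}
Indeed, the obstruction at a vertex $v\neq v_0,v_1$ is $Q1_v=0$. For $e_0$ we redefine the label on the side of $f_0$ so that \eqref{eq:labels} holds there too.

Orient the edges according to $T$. Each face other than $f_0$ lies on the left of exactly one edge $e\notin T$. Hence
\[
\sum_{e\notin T}\eps_e\,e=2\sum_{f\neq f_0}w_f-\sum_{e\notin T}(l_e+r_e)=\text{const}+\sum_{e\in T}(l_e+r_e),
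\]
with a constant independent of $T$. For an oriented edge let $w_e=l_e$ if $\eps_e=1$, and $w_e=r_e$ if $\eps_e=-1$. Then $l_e+r_e+e=2w_e$. The torsion subgroup of $N$ injects into $H$, so we may divide by $2$, and get
\[
\theta_T-\theta_{T_0}=\sum_{e\in T_0}w_e-\sum_{e\in T}w_e.
\]

Now orient the edges at a vertex $v$ towards $v$. Going counterclockwise we cross each of them from left to right. By \eqref{eq:labels}, the initial segment of $r_v$ just before $e$ has class $-l_e$, and the one just after $e$ has class $-r_e$, up to a constant depending on $v$. Multiply the column $u$ of $F$ by $g_u$. Up to a monomial factor the row $v$ becomes
\[
\sum_{e=uv}\eps_e\,z^{-w_e}(\mathbf b_v-\mathbf b_u),
\]
where the $\mathbf b_u$ are the standard row vectors and $\mathbf b_{v_0}=0$. By the matrix-tree theorem the determinant of this matrix is $\sum_T\eps(T)\prod_{e\in T}z^{-w_e}$, with $T$ oriented away from $v_0$.
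\end{proof}

\begin{proposition}\label{prop:torsion}
We have $\mu-\mu(0)=m_K$.
\end{proposition}

\begin{proof}
Let $\chi$ be a non-trivial character of $H$. For $r\in\C$ define a character of $\Lambda^*$ by $\chi_r(\theta)=\chi(\theta)\exp(r\,\theta(h))$. For $v\neq v_0$ we have $(Q1_v)(h)=e_0(1_v)$, which is $1$ for $v=v_1$ and $0$ otherwise. So $\chi_r$ factors through $N$.

By the fundamental identity of Fox calculus, $\chi_r(F)$ sends the vector $(\chi_r(g_u)-1)_u$ to $(\chi_r(r_v)-1)_v$. The only non-zero entry of the latter is $\exp(r)-1$ at $v_1$. By Cramer's rule,
\[
(\chi_r(g_u)-1)\det\chi_r(F)=(\exp(r)-1)\cdot\big(\text{the $(v_1,u)$ cofactor of }\chi_r(F)\big).
\]
Choose $u$ with $\chi(g_u)\neq1$. Then $\det\chi_r(F)$ vanishes at $r=0$. By (T3) its derivative there is $\pm\chi(g)\chi(\tor)(\chi(e_0)-1)$, where the unit $\pm[g]$ does not depend on $\chi$.

By Lemma \ref{lm:fox} and \eqref{eq:difference}, the same derivative is $\sum_s\chi(s)(\mu(s+e_0)-\mu(s))$, again up to a unit independent of $\chi$. Regard $\mu$ as an element of $\Q[H]$, and put $\partial=[e_0/2]-[-e_0/2]$, where the halves are taken in $H$. As $\chi\neq1$ was arbitrary and $\partial$ has augmentation zero, we obtain
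\[
\partial\mu=\pm[g']\,\partial\tor\qquad\text{for some }g'\in H.
\]
Both $\partial\mu$ and $\partial\tor$ are odd functions on $H$. Hence $[2g']$ fixes $\partial\tor$, and so does $[g']$. Thus $\partial\mu=\pm\partial\tor$.

Modulo $\Z$, both $\partial\mu$ and $\partial\tor$ are the function $x\mapsto-b(e_0,x)$, by Proposition \ref{prop:weil} and (T2). If $e_0\neq0$ in $H$, this function is different from its negative, so the sign is positive. If $e_0=0$ in $H$, then $\partial=0$. In either case $\mu-\tor$ is invariant under translation by $e_0$. The edges generate $H$, so $\mu-\tor$ is constant.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:split} and Propositions \ref{prop:weil} and \ref{prop:torsion}, there is an integer $c$ with
\[
\cV(m_K)\cong\bigoplus_{i,j}\Kho^{i,j}(K)\otimes\omega^{-j/2-c}.
\]
So $M(K)$ is free, and the summand $(i,j)$ gives generators of weight $j/2+c$. Let $W^\pm(t)$ be the sum of $t^k$ over the weights $k$ of the generators of $M^\pm(K)$. On the diagonal $j-2i=-\sigma(K)$ the parity of $i$ is determined by that of $j/2$. Since $M^+(K)$ and $M^-(K)$ live in weights of opposite parity, we get
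\[
t^cV_K(t)=\pm\big(W^+(t)-W^-(t)\big).
\]
Every knot satisfies $V_K(1)=1$ and $V_K'(1)=0$. By Lemma \ref{lm:weights}, $W^+-W^-$ also has value $1$ and derivative $0$ at $t=1$. So the sign is positive and $c=0$. This proves (1), and (2) follows because $R$ has Hilbert series $(1-t^4)^{-1}(1-t^6)^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
The module $M(K)$ depends only on the oriented manifold $\Sigma(K)$, so $V_K=V_{K'}$. Mullins \cite{Mul} expresses the Casson--Walker invariant of $\Sigma(K)$ as a linear combination of $\sigma(K)$ and $V'_K(-1)/V_K(-1)$ with non-zero coefficients. Hence $\sigma(K)=\sigma(K')$, and Theorem \ref{thm:main}(1) applies. For quasi-alternating knots the reduced integral groups are free, and determined by the Jones polynomial and the signature \cite{MO}, \cite[\S5]{ORS}.
\end{proof}

\section{Calculations}

The Serre derivative $\mathfrak D$ is a derivation which maps $M_k^\pm(K)$ to $M_{k+2}^\pm(K)$. It differs from $q\partial_q$ by a multiple of the Eisenstein series of weight $2$. When the determinant is small, this operator and Lemma \ref{lm:weights} suffice to find the weights.

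\subsection{Prime determinant}
If $|H|=p$ is prime, the Weil representation is the sum of two irreducible representations of dimensions $(p\pm1)/2$, the even and the odd functions on $H$. The first part of Theorem \ref{thm:prime} is then an instance of the no-gap lemma of Candelori and Franc \cite{CF}, whose short proof we include.

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Suppose that $M^\pm(K)$ has a generator of weight $k$, none of weight $k+2$, and one of larger weight. Let $M'$ be the submodule spanned by the generators of weight at most $k$. It contains all of $M^\pm(K)$ in weights up to $k+2$, so $\mathfrak DM'\subset M'$. The generators of $M'$ therefore span a subbundle over $\HH$ which is closed under differentiation, and hence constant. This is a proper non-zero subrepresentation, a contradiction. Now (1) follows from Theorem \ref{thm:main}(2).

For (2), notice that by (1) and Lemma \ref{lm:weights} the exponents with positive coefficient lie in an interval of length at most $p-1$. Those with negative coefficient lie in an interval of length at most $p-3$. The reduced version of Turner's spectral sequence \cite{Turner} starts at reduced mod $2$ Khovanov homology, has differentials of bidegree $(1,2r)$, and converges to a single class in homological degree $0$. If the homology lies on one diagonal, only $r=1$ occurs. So each exponent with negative coefficient is adjacent to one with positive coefficient, and the span is at most $p$.

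The absolute values of the coefficients add up to $p$. This leaves finitely many polynomials up to powers of $t$, and the power is fixed by $V_K'(1)=0$.
\end{proof}

\subsection{Determinants three and five}
For prime determinant, the generators of $M^\pm(K)$ cannot all have the same weight if there are at least two of them. Otherwise $\mathfrak D$ would annihilate each of them, as $R$ is zero in weight $2$, and each would span a subrepresentation.

Let $K$ be thin with determinant $3$, and let $a$ be the value of $m_K$ on a generator of $H$. By Lemma \ref{lm:weights} the weights add up to $12a$ in each of $M^\pm(K)$. Hence
\[
V_K(t)=t^{6a-1}+t^{6a+1}-t^{12a}.
\]
The right-handed trefoil has $a=\frac13$. The branched double cover of $T(3,4)$ bounds the $E_6$ plumbing, its correction terms are $\pm(\frac32,\frac16,\frac16)$, and $a=\frac23$. These are the two examples of the introduction. In the second, no two exponents are adjacent. So by the proof of Theorem \ref{thm:prime}(2), the branched double cover alone forces the mod $2$ homology of $T(3,4)$ to leave the diagonal, and its integral odd Khovanov homology to have $2$-torsion.

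Now let $K$ be thin with determinant $5$, and put $a=m_K(x)+m_K(2x)$ for a generator $x$. This is an integer, because $\beta(x)+\beta(2x)=5\beta(x)=0$. The three weights of $M^+(K)$ add up to $12a$. They have no gaps and are not all equal, so divisibility by $3$ forces them to be distinct. Therefore
\[
V_K(t)=t^{4a-2}+t^{4a}+t^{4a+2}-t^{6a-1}-t^{6a+1}.
\]
For the figure-eight knot the non-zero values of $m_K$ are $\pm\frac15$. So $a=0$ and $V_K=t^{-2}-t^{-1}+1-t+t^2$. For $T(2,5)$ they are $\frac25$ and $\frac35$. So $a=1$ and $V_K=t^2+t^4-t^5+t^6-t^7$.

\subsection{Thick knots}\label{ss:thick}
The branched double cover of $K=T(3,5)$ is the Poincar\'e sphere. Thus $M(K)=R$, and the right hand side of Theorem \ref{thm:main}(2) is $1$. But
\[
V_K(t)=t^4+t^6-t^{10}=1-(1-t^4)(1-t^6),
\]
so the theorem cannot hold for all knots. This polynomial is the numerator of the Hilbert series of the ideal $(c_4,c_6)\subset R$, which defines the same sheaf on $\Mb$ as $R$ itself.

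Even for thin knots, the rational groups leave out the torsion classes, and in examples such as $T(3,4)$ these are involved in the non-zero Steenrod squares. Corollary \ref{cor:cover} suggests the following.

\begin{question}
Let $K$ be a thin knot. Does $\Sigma(K)$ determine the integral odd Khovanov homology of $K$, together with the operations $\Sq^2_0$ and $\Sq^2_1$ of \cite{Sch}?
\end{question}

\end{document}
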